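\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\Wh}{Wh}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\title{The Berger Conjecture for Spherical Space Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

A Riemannian metric is called Besse if all of its geodesics are closed.
By a theorem of Wadsley the geodesics then have a common period, and
Berger conjectured that on a simply connected manifold none of them
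closes up earlier. For spheres this is now a theorem. It is due to
Gromoll and Grove \cite{GG} in dimension two, to Radeschi and Wilking
\cite{RW} in dimension at least four, and in dimension three, after
first steps by Olsen \cite{Ols}, to Dittmer \cite{Di}.

On a quotient of a sphere there are usually shorter geodesics, and the
question corresponding to Berger's is whether their lengths are those
of the round metric. If the fundamental group has even order, the
metric even has constant curvature; this is the theorem of Pries
\cite{Pr} and of Lin and Schmidt \cite{LS}, which in dimension three
also needs \cite{Di}. The reason is that a free isometric involution
translates every geodesic. A deck transformation of odd order
translates only a small family of geodesics. In this case we know of no
earlier result on the lengths which occur, nor on the manifolds which
occur beyond the topology of the universal cover. The closest analogue
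is the determination of the periods on two dimensional Besse orbifolds
by Lange \cite{La}.

Our first theorem extends the Berger Conjecture from spheres to all
spherical space forms.

\begin{thm}\label{lengths}
  Let $M$ be a closed Besse manifold of dimension $n\geq 3$ and let
  $M\to M_0$ be a simple homotopy equivalence, for instance a
  diffeomorphism, to a space form of curvature one. After rescaling
  the metric of $M$, the two manifolds have the same marked length
  spectrum. More precisely, the closed geodesics of a given length in
  a given free homotopy class form either the empty set for both
  manifolds, or connected manifolds of the same dimension.
\end{thm}

We next ask which manifolds can carry a Besse metric at all. By the
Bott--Samelson Theorem an odd dimensional one is the quotient of a
homotopy sphere by a free action of a finite group. There are many such
quotients besides the space forms, already for cyclic groups.

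\begin{thm}\label{topology}
  Let $M$ be a closed Besse manifold of odd dimension $n\geq 3$.
  Suppose that $\pi_1(M)$ is cyclic, or that $n=5$, or that $n+1$ is a
  power of two. Then $M$ is simple homotopy equivalent to a spherical
  space form.
\end{thm}

In particular this determines the simple homotopy types and the marked
length spectra of all Besse manifolds of dimension five and seven.
There is also a restriction on the fundamental group which does not
come from topology. Petrie \cite{Pe} showed that the nonabelian groups
of order $3p$, $p>3$ a prime, act freely and smoothly on homotopy
spheres.

\begin{thm}\label{group}
  In the fundamental group of a closed Besse manifold of dimension at
  least three, every subgroup of order $3p$, $p$ a prime, is cyclic.
\end{thm}

This follows from a metric property of Besse spheres. Under the
assumption $K\geq 1$ the inequality below is part of Toponogov's
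Theorem; here no curvature bound is assumed.

\begin{thm}\label{perimeter}
  Let $\Sigma$ be a Besse homotopy sphere of dimension at least three
  whose prime geodesics have length $2\pi$. Then
  \[
  d(x,y)+d(y,z)+d(z,x)\leq 2\pi
  \]
  for all $x,y,z\in\Sigma$. If equality holds for three distinct
  points, there is a unit speed geodesic $c$ with $c(0)=x$,
  $c(d(x,y))=y$ and $c(d(x,y)+d(y,z))=z$.
\end{thm}

The main step towards Theorems~\ref{lengths} and~\ref{topology} is to
assign rotation angles to each deck transformation by Morse theory, and
to show that they compute the Reidemeister torsion. We use the
Berger Conjecture for spheres throughout. Using equivariant perfectness
to find the topology of the critical manifolds is an idea from
\cite{Ols}; Mazzucchelli and Radeschi \cite{MR} used it for convex
contact spheres. Formulas for the torsion in terms of closed orbits go
back to Milnor and Fried \cite{Fri}, and our computation is of the kind
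made by Freed \cite{Fre} for Seifert fibrations. Theorem~\ref{perimeter}
rests on the subadditivity of critical levels under loop products; see
\cite{GH}. We do not prove that a Besse metric with nontrivial
fundamental group of odd order has constant curvature, and we do not
determine the homeomorphism type; see Section~\ref{conseq}.

\section{Preliminaries}\label{prelim}

Let $M$ be a closed connected Besse manifold of dimension $n\geq 3$,
with universal cover $\Sigma$ and deck group $\Gamma$. By the
Bott--Samelson Theorem, $\Gamma$ is finite and $\Sigma$ has the
integral cohomology ring of a compact rank one symmetric space; see
\cite[Theorem 7.37]{Be} and \cite{Mc}. If $n$ is odd, $\Sigma$ is
therefore a homotopy sphere. If $n$ is even, every nontrivial deck
transformation has Lefschetz number zero and so changes the sign of the
generator of the cohomology ring; hence $|\Gamma|\leq 2$. For all four
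theorems we may thus assume that $\Sigma$ is a homotopy sphere.

By \cite{RW} for $n\geq 4$ and \cite{Di} for $n=3$, all prime geodesics
of $\Sigma$ have the same length, which we scale to be $2\pi$. The
geodesic flow $\phi_t$ is then a free action of $S^1=\R/2\pi\Z$ on
$T^1\Sigma$. The quotient $G$ is a closed symplectic manifold of
dimension $2n-2$, and its symplectic class is a nonzero multiple of the
Euler class $u$ of $T^1\Sigma\to G$; see \cite[Chapter 2]{Be}. The
group $\Gamma$ acts freely on $T^1\Sigma$, commutes with the flow, and
acts symplectically on $G$.

We use the following facts about the energy function
$\E(c)=\int_0^1|\dot c|^2\,dt$ on the free loop space of a Besse
manifold. It is a Morse--Bott function, and if the manifold is
orientable and odd dimensional, all indices are even; see \cite{Wi}. If
the manifold is orientable and spin, all negative bundles are
orientable; see \cite{RW}. The next lemma is well known.

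\begin{lemma}\label{conj}
  Counted with multiplicity, every unit speed geodesic of $\Sigma$ has
  $n-1$ conjugate points in $(0,2\pi)$ and $n-1$ at time $2\pi$.
\end{lemma}

\begin{proof}
  All normal Jacobi fields are $2\pi$-periodic, which gives the second
  claim. It also shows that each periodic normal field is the sum of a
  periodic Jacobi field and a field vanishing at time $0$. So the index
  of a closed geodesic in the free loop space $\Lambda\Sigma$ equals its
  index with fixed endpoints. Let $k$ be the number of conjugate points
  in $(0,2\pi)$. The $j$-fold iterates form a critical manifold
  $T^1\Sigma$ of index $jk+(j-1)(n-1)$, and this is at least $k+2$ for
  $j\geq 2$. Hence $k$ is the lowest degree in which
  $H_*(\Lambda\Sigma,\Sigma;\Z_2)$ is nonzero. For a homotopy sphere
  this degree is $n-1$.
\end{proof}

Let $a\in\Gamma$ have order $p>1$; we do not assume $p$ to be prime.
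For $\theta\in S^1$ put
\[
C_\theta(a)=\{v\in T^1\Sigma\mid a_*v=\phi_\theta v\},\qquad
Q_\theta(a)=C_\theta(a)/S^1\subseteq G .
\]
Since $\Gamma$ and $S^1$ act freely, these sets are empty unless
$\theta$ has order exactly $p$. The fixed point set $F(a)$ of $a$ in
$G$ is the disjoint union of the $Q_\theta(a)$. Each of its components
is a closed symplectic submanifold, so $u^j\neq 0$ rationally on any
component of dimension at least $2j$. Reversing geodesics gives a
diffeomorphism $Q_\theta(a)\cong Q_{-\theta}(a)$. We put $F(1)=G$.

Let $\Lambda_a$ be the Hilbert manifold of curves $c\colon\R\to\Sigma$
of class $W^{1,2}_{\mathrm{loc}}$ with $c(t+1)=a\,c(t)$. It covers a
component of the free loop space of $\Sigma/\langle a\rangle$. The
critical points of $\E$ on $\Lambda_a$ are the geodesics
$t\mapsto\exp(rtv)$ with $r>0$ and $v\in C_r(a)$. Accordingly, the
closed geodesics of $M$ of length $r$ in the free homotopy class of $a$
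form the quotient of $C_r(a)$ by the centralizer of $a$.

\begin{lemma}\label{displ}
  We have $d(x,ax)\geq 2\pi/p$ for all $x$. If equality holds, the
  initial vector of every minimal geodesic from $x$ to $ax$ lies in
  $C_{2\pi/p}(a)$.
\end{lemma}

\begin{proof}
  The minimum of $\E$ on $\Lambda_a$ is a critical value, so it is at
  least $(2\pi/p)^2$. A minimal geodesic from $x$ to $ax$ extends to an
  element of $\Lambda_a$ of energy $d(x,ax)^2$. In the case of equality
  this element is a minimum, hence a critical point.
\end{proof}

\section{The Perimeter of Triangles}\label{triangles}

Let $\Omega_{xy}$ be the Hilbert manifold of paths $[0,1]\to\Sigma$
from $x$ to $y$, and put $\Omega^r_{xy}=\{\E\leq r^2\}$. With
coefficients in $\Z_2$, the homology of $\Omega_{xy}$ has one generator
$t_j$ in each degree $j(n-1)$, and concatenation sends $t_i\times t_j$
to $t_{i+j}$. Let $\ell_j(x,y)$ be the infimum of all $r$ for which
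$t_j$ is represented in $\Omega^r_{xy}$. Thus $\ell_0=d$.

Given $r,s>0$, we form the concatenation $\alpha*\beta$ with its break
at time $r/(r+s)$. Then
\begin{equation}\label{concat}
  \E(\alpha*\beta)=(r+s)\Big(\frac{\E(\alpha)}{r}+\frac{\E(\beta)}{s}\Big).
\end{equation}
So $\Omega^r_{xy}*\Omega^s_{yz}\subseteq\Omega^{r+s}_{xz}$, and
\begin{equation}\label{subadd}
  \ell_{i+j}(x,z)\leq \ell_i(x,y)+\ell_j(y,z).
\end{equation}
Taking $i=0$ or $j=0$ shows that the functions $\ell_j$ are continuous.

\begin{lemma}\label{levels}
  We have $\ell_1(x,y)\leq 2\pi-d(x,y)$ and
  $\ell_2(x,y)\geq 2\pi+d(x,y)$.
\end{lemma}

\begin{proof}
  By continuity we may assume that $x$ and $y$ are distinct and not
  conjugate along any geodesic. Write $d=d(x,y)$. A geodesic from $x$
  to $y$ shorter than $2\pi$ is an arc of a prime closed geodesic, and
  the complementary arc has length at least $d$. So its length is at
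  most $2\pi-d$, and by Lemma~\ref{conj} its index is at most $n-1$.
  Every other geodesic from $x$ to $y$ is back at $x$ after length
  $2\pi$. So its length is at least $2\pi+d$ and its index is at least
  $2n-2$. Hence for $|r-2\pi|<d$ the space $\Omega^r_{xy}$ has the
  homotopy type of a complex of dimension at most $n-1$, from which
  $\Omega_{xy}$ is obtained by attaching cells of dimension at least
  $2n-2$. It carries $t_1$ but not $t_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{perimeter}]
  Put $r=2\pi-d(x,y)$ and $s=2\pi-d(y,z)$. By Lemma~\ref{levels} and
  \eqref{subadd},
  \[
  2\pi+d(x,z)\leq\ell_2(x,z)\leq\ell_1(x,y)+\ell_1(y,z)\leq r+s,
  \]
  which is the inequality.

  Now suppose that equality holds, so that $\ell_2(x,z)=r+s$. Let
  $K\subseteq\Omega_{xy}$, $K'\subseteq\Omega_{yz}$ and
  $K''\subseteq\Omega_{xz}$ be the compact sets of geodesics of length
  $r$, $s$ and $r+s$. It suffices to show that $K*K'$ meets $K''$.
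  Indeed, we then have a unit speed geodesic $\gamma$ with
  $\gamma(0)=x$, $\gamma(r)=y$ and $\gamma(r+s)=z$, and we take
  $c(t)=\gamma(-t)$.

  If $K*K'$ misses $K''$, choose neighborhoods $U,U',U''$ of the three
  sets such that $U*U'$ misses $U''$. We use the Deformation Lemma
  \cite[Chapter II.3]{St}. For a neighborhood $W$ of the critical set
  at a level $e$ and for all small $\epsilon>0$, it gives a deformation
  which does not increase $\E$, which moves $\{\E\leq e+\epsilon\}$ into
  $\{\E\leq e-\epsilon\}\cup W$, and which moves
  $\{\E\leq e+\epsilon\}\setminus W$ into $\{\E\leq e-\epsilon\}$. Fix
  an $\epsilon$ that works for $U$, $U'$ and $U''$. For every
  $\delta\in(0,\epsilon)$ we can then represent $t_1$ by a cycle in
  $\Omega_{xy}$ which has energy at most $r^2+\delta$, and at most
  $r^2-\epsilon$ outside $U$. We do the same in $\Omega_{yz}$. By
  \eqref{concat}, for small $\delta$ the concatenation of the two
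  cycles has energy at most $(r+s)^2+\epsilon$, and outside $U*U'$ its
  energy is bounded by a constant smaller than $(r+s)^2$. The
  deformation belonging to $U''$ moves this cycle strictly below the
  level $(r+s)^2$. As the cycle represents $t_2$, this is a
  contradiction.
\end{proof}

As a first application we recover the theorem of Lin and Schmidt.

\begin{cor}\label{even}
  If $|\Gamma|$ is even, then $M$ has constant curvature one.
\end{cor}

\begin{proof}
  Let $a$ have order two. By Lemma~\ref{displ} and
  Theorem~\ref{perimeter},
  \[
  \pi\leq d(x,ax)\leq d(x,y)+d(y,ax)\leq 2\pi-d(x,ax)\leq\pi
  \]
  for all $x$ and $y$. So every $y$ lies on a minimal geodesic of
  length $\pi$ from $x$ to $ax$. Taking $y$ close to $x$, we see that
  every geodesic from $x$ minimizes up to length $\pi$. Thus $\Sigma$
  is a Blaschke sphere, and it is round by the theorem of Berger,
  Kazdan, Weinstein and Yang; see \cite[Appendices D and E]{Be} and
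  \cite{Ya}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{group}]
  If $|\Gamma|$ is even, $M$ is a space form and the claim is classical;
  see \cite[Section 5.3]{Wo}. So let $p$ be odd. A noncyclic group of
  order $3p$ maps onto $\Z_3$ in such a way that all elements outside
  the kernel have order three. Two distinct elements $a,b$ with the
  same nonzero image have the property that $a$, $b$ and $ab$ all have
  order three. We show that this is impossible in $\Gamma$.

  If $a$ has order three, Theorem~\ref{perimeter} applied to $x$, $ax$,
  $a^2x$ gives $d(x,ax)\leq 2\pi/3$. By Lemma~\ref{displ} equality
  holds for all $x$. The same is true for $b$ and $ab$, so the points
  $a^{-1}x$, $x$, $bx$ have mutual distances $2\pi/3$. By the equality
  case there is a unit speed geodesic $c$ which passes through them at
  times $0$, $2\pi/3$ and $4\pi/3$. By Lemma~\ref{displ} it satisfies
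  $c(t+2\pi/3)=a\,c(t)$. Hence $bx=c(4\pi/3)=ax$ and $a=b$.
\end{proof}

\section{Topology of the Critical Manifolds}\label{critical}

In Sections~\ref{critical} to~\ref{simple} we assume that $\Gamma$ is
nontrivial of odd order, unless we say otherwise. Then $n$ is odd, and
we write $n=2m-1$.

\begin{lemma}\label{cohomG}
  Over every field the cohomology of $G$ lies in even degrees and has
  total dimension $2m$. The group $\Gamma$ acts trivially on
  $H^*(G;\Q)$.
\end{lemma}

\begin{proof}
  The space $T^1\Sigma$ has the cohomology of $S^{n-1}\times S^n$. By
  the Gysin sequence and Poincar\'e duality, the odd Betti numbers of
  $G$ vanish and $b_0,b_2,\dots,b_{2n-2}$ are all one, except that
  $b_{n-1}=2$. The nonzero classes $u^j$ are invariant, and they span a
  subspace of $H^*(G;\Q)$ of codimension one. A group of odd order acts
  trivially on a one dimensional rational vector space.
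\end{proof}

\begin{prop}\label{angles}
  Let $a\neq 1$. There are integers
  $m_\theta(a)=m_{-\theta}(a)\geq 0$ with $\sum_\theta m_\theta(a)=2m$
  and the following property. If $m_\theta(a)=0$, then $Q_\theta(a)$ is
  empty. Otherwise it is a connected manifold with the dimension and
  the integral homology groups of $\CP^{m_\theta(a)-1}$.
\end{prop}

\begin{proof}
  We use induction on the order $p$ of $a$. Smith Theory will show that
  $F(a)$ has no odd rational cohomology, and this makes the energy
  function perfect. A change of generator then turns any given
  $C_\theta(a)$ into the minimum of the energy function, where Morse
  theory controls its integral homology. This control is what the next
  step of the induction needs.

  Let $q$ be a prime divisor of $p$. By the induction hypothesis, or by
  Lemma~\ref{cohomG} if $p=q$, the total $\Z_q$-Betti number of
  $F(a^q)$ is $2m$. The element $a$ generates an action of $\Z_q$ on
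  $F(a^q)$ with fixed point set $F(a)$. By the Smith inequality
  \cite[Theorem III.4.1]{Br} the total Betti number of $F(a)$ is at
  most $2m$ over $\Z_q$, and hence over $\Q$. On the other hand, the
  Euler characteristic of $F(a)$ is the Lefschetz number of $a$ on $G$,
  which is $2m$. So $H^*(F(a);\Q)$ lies in even degrees and has
  dimension $2m$. We define $m_\theta(a)$ to be the dimension of
  $H^*(Q_\theta(a);\Q)$. Since $\theta\neq-\theta$ whenever this number
  is nonzero, we have $m_\theta(a)\leq m$.

  Suppose that $Q=Q_\theta(a)$ is nonempty, with $\theta=2\pi j/p$. If
  $jj^*\equiv 1\bmod p$, then $Q=Q_{2\pi/p}(a^{j^*})$. After replacing
  $a$ by $a^{j^*}$ we may therefore assume that $\theta=2\pi/p$. Then
  $C=C_\theta(a)$ is the set of minima of $\E$ on $\Lambda_a$.

  The circle $\T=\R/p\Z$ acts on $\Lambda_a$ by shifting the parameter.
  On a connected critical manifold $N$ it acts with finite isotropy
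  groups, and $N/\T$ is a component of $F(a)$. The manifold
  $\Sigma/\langle a\rangle$ is a $\Z_2$-homology sphere, so it is
  orientable and spin. Hence the index $\lambda(N)$ is even and the
  negative bundle is orientable. In equivariant Morse theory \cite{Hi}
  the manifold $N$ thus contributes $H^{*-\lambda(N)}(N/\T;\Q)$, which
  lies in even degrees. By Lemma~\ref{conj} only finitely many $N$
  contribute in a given degree. All boundary maps vanish, and we get
  \[
  \dim H^i_\T(\Lambda_a;\Q)=\sum_N\dim H^{i-\lambda(N)}(N/\T;\Q).
  \]
  The space $\Lambda_a$ fibers over $\Sigma$ with fiber $\Omega\Sigma$,
  so it is $(n-2)$-connected. The left hand side is therefore equal to
  one for every even $i\leq n-3$. The case $i=0$ shows that $C$ and $Q$
  are connected. Let $\dim Q=2k$. The classes $1,u,\dots,u^k$ are
  nonzero on $Q$, so $k\leq m-1$.

  Assume first that $k\leq m-2$, that is, $2k\leq n-3$. Then $Q$
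  accounts for all of the cohomology in degrees $0,2,\dots,2k$. It
  follows that $m_\theta(a)=k+1$ and that all other critical manifolds
  have index at least $2k+2$. Hence
  $H_i(C;\Z)\cong H_i(\Lambda_a;\Z)=0$ for $1\leq i\leq 2k$. So the
  closed orientable manifold $C$ of dimension $2k+1$ is an integral
  homology sphere, and the Gysin sequence gives the homology of $Q$.

  If $k=m-1$, then $m_\theta(a)=m$, and all other critical manifolds
  have index at least $n-1$. Hence $H_i(C;\Z)=0$ for $1\leq i\leq n-3$.
  For $n\geq 5$ Poincar\'e duality shows that the $n$-manifold $C$ is
  an integral homology sphere, and we conclude as before. For $n=3$ the
  manifold $Q$ is an orientable surface with $b_1=0$, so it is $S^2$.
\end{proof}

Let $R_a\in O(2m)$ be a rotation which has $e^{i\theta}$ as an
eigenvalue of multiplicity $m_\theta(a)$ for every $\theta$. It is
unique up to conjugacy and depends only on the conjugacy class of $a$.
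All its eigenvalues are primitive $p$th roots of unity. If $\Sigma$ is
the unit sphere, then $Q_\theta(a)$ is the projective space of the
$e^{i\theta}$-eigenspace of the orthogonal matrix $a$, so $R_a$ is
conjugate to $a$.

\begin{cor}\label{powers}
  If $a^j\neq 1$, then $R_{a^j}$ is conjugate to $R_a^j$.
\end{cor}

\begin{proof}
  The rational cohomology of $Q_\theta(a^j)$ is generated by $u$, so
  $a$ acts trivially on it. The fixed point set of $a$ in
  $Q_\theta(a^j)$ is the union of the $Q_{\theta'}(a)$ with
  $j\theta'=\theta$. The Lefschetz formula gives
  $m_\theta(a^j)=\sum_{j\theta'=\theta}m_{\theta'}(a)$.
\end{proof}

\section{Reidemeister Torsion and the Length Spectrum}\label{torsion}

Let $\Gamma$ be cyclic of odd order $p$, and let
$\psi\colon\Gamma\to\C^*$ be a nontrivial character. For a finite
$\Gamma$-complex $X$ put
$C_*(X;\psi)=C_*(X)\otimes_{\Z\Gamma}\C_\psi$. This complex is acyclic
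if $\Gamma$ acts trivially on $H_*(X;\Q)$. If in addition the action is
free, we write $\tau_\psi(X/\Gamma)$ for the absolute value of its
Reidemeister torsion; see \cite{Mi}. We normalize it so that a circle
with holonomy $z\neq 1$ has torsion $|1-z|$. It is a simple homotopy
invariant, and by \cite{Ch} it does not depend on the cell structure.

We need the product formula for filtered complexes; see
\cite[Section 3]{Mi} and \cite{Fre}. Let $X$ be filtered by invariant
subcomplexes $X_k$, and suppose that the spectral sequence of
$C_*(X;\psi)$ has $E^2=0$. Choose bases of the groups
$H_*(X_k,X_{k-1};\psi)$, which make up $E^1$. Then $\tau_\psi(X/\Gamma)$
is the product of the torsions of the complexes $C_*(X_k,X_{k-1};\psi)$,
taken with respect to these homology bases, and of the torsion of the
based complex $(E^1,d^1)$, graded by total degree.

For a generator $b$ of $\Gamma$ put $\mu(b)=m_{2\pi/p}(b)$. This is the
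Euler characteristic of the family of unparametrized closed geodesics
of length $2\pi/p$ in the class $b$. If $a$ is a fixed generator and
$jj^*\equiv 1\bmod p$, then $m_{2\pi j/p}(a)=\mu(a^{j^*})$. So $\mu$
determines $R_a$, and we have $\mu(b)=\mu(b^{-1})$ and
$\sum_b\mu(b)=2m$.

\begin{prop}\label{formula}
  With the product taken over all generators $b$ of $\Gamma$,
  \[
  \tau_\psi(M)^2=\prod_b|1-\psi(b)|^{\mu(b)}.
  \]
\end{prop}

\begin{proof}
  We compute $\tau_\psi(T^1M)$ from each of the two fibrations of
  $T^1\Sigma$.

  First filter $T^1\Sigma$ by the preimages of the skeleta of an
  invariant triangulation of $\Sigma$. The relative complexes come from
  integral complexes with free homology, so they have torsion one with
  respect to integral bases. The term $E^1$ consists of two copies of
  $C_*(\Sigma;\psi)$, in rows $0$ and $n-1$. As $n-1$ is even,
  $\tau_\psi(T^1M)=\tau_\psi(M)^2$.

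  Next choose a smooth $\Gamma$-invariant triangulation of $G$ in which
  each simplex is fixed pointwise by its stabilizer \cite{Il}, and
  filter $T^1\Sigma$ by the preimages of its skeleta. The preimages of
  the open simplices form an invariant Whitney stratification, so the
  filtration is by subcomplexes of an invariant triangulation
  \cite{Go}. Now $E^1=C_*(G;\psi)\otimes H_*(S^1)$, and $E^2=0$ by
  Lemma~\ref{cohomG}. The complex $C_*(G;\psi)$ has a basis with one
  element for each orbit of simplices on whose stabilizer $\psi$ is
  trivial. In $H_*(S^1)$ we use the class of a point and the
  fundamental class. The two rows of $E^1$ are then the same based
  complex, shifted by one degree, and their torsions cancel.

  It remains to multiply the contributions of the simplices. The
  stabilizer in $\Gamma$ of a geodesic $\gamma\in G$ acts freely on
  $\gamma$ by translations. So it has a unique generator $b_\gamma$
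  which translates by $2\pi/|b_\gamma|$, where $|b|$ denotes the order
  of $b$. Each set $Z(b)=\{\gamma\mid b_\gamma=b\}$ is a union of open
  simplices. Let $z(b)$ be the alternating number of these simplices.
  The orbit of an open simplex $\sigma\subseteq Z(b)$ contributes the
  torsion of $(\bar\sigma,\partial\sigma)\times(S^1/\langle b\rangle)$.
  This is $w(b)^{(-1)^{\dim\sigma}}$, where $w(b)>0$ is the torsion of
  the circle $S^1/\langle b\rangle$, with respect to the chosen homology
  basis if $\psi(b)=1$. It depends only on $b$ and $\psi$, and it equals
  $|1-\psi(b)|$ if $\psi(b)\neq 1$. The orbit consists of $p/|b|$
  simplices, so
  \[
  \tau_\psi(T^1M)=\prod_{b\in\Gamma}w(b)^{z(b)|b|/p}.
  \]

  If $b$ is a generator, then $\psi(b)\neq 1$ and
  $Z(b)=Q_{2\pi/p}(b)$, so $z(b)=\mu(b)$. We claim that $z(b)=0$ for
  all other $b$. Put $Q(b)=Q_{2\pi/|b|}(b)$ for $b\neq 1$, and
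  $Q(1)=G$. Then $Q(b)$ is the disjoint union of the $Z(b')$ for which
  $|b|$ divides $|b'|$ and $(b')^{|b'|/|b|}=b$. The fixed point set of
  $\Gamma$ in $Q(b)$ is the union of those $Z(b')$ for which $b'$ is a
  generator. Since $\Gamma$ acts trivially on $H^*(Q(b);\Q)$, this
  fixed point set has the same Euler characteristic as $Q(b)$. Hence
  the sum of the remaining $z(b')$ is zero. One of its terms is $z(b)$,
  and the others belong to nongenerators of larger order. The claim
  follows by descending induction on $|b|$.
\end{proof}

We recall the Independence Lemma of Franz; see \cite[Section 12]{Mi}.
Let $e_b$ be integers, indexed by the generators of a finite cyclic
group, with $e_b=e_{b^{-1}}$ and $\sum e_b=0$. If
$\prod_b(1-\psi(b))^{e_b}=1$ for all nontrivial characters $\psi$, then
all $e_b$ vanish.

\begin{proof}[Proof of Theorem~\ref{lengths}]
  Here $\Gamma$ is arbitrary. We identify it with $\pi_1(M_0)$ by the
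  given map. In both manifolds the contractible closed geodesics have
  the lengths $2\pi j$, and for each $j$ they form the unit tangent
  bundle. Let $a\neq 1$. The given map lifts to a simple homotopy
  equivalence between the covers with fundamental group
  $\langle a\rangle$, so these covers have the same torsions.

  Suppose that $|\Gamma|$ is odd. We apply Proposition~\ref{formula} to
  both covers and obtain functions $\mu$ and $\mu_0$. The Independence
  Lemma with $e_b=\mu(b)-\mu_0(b)$ gives $\mu=\mu_0$. So the numbers
  $m_\theta(a)$ are the same for $M$ and $M_0$. By
  Proposition~\ref{angles}, the set $C_r(a)$ is empty if $m_r(a)=0$,
  and otherwise it is a connected manifold of dimension $2m_r(a)-1$.
  The theorem follows on dividing by the centralizer of $a$.

  If $|\Gamma|$ is even, $M$ is a space form by Corollary~\ref{even}.
  The classification of lens spaces by their torsion
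  \cite[Section 12]{Mi} shows that $a$ has the same eigenvalues in both
  orthogonal representations, and these determine the sets $C_r(a)$.
\end{proof}

\section{The Simple Homotopy Type}\label{simple}

We first recall some group theory; see \cite[Sections 5.3--5.5]{Wo}.
Since $\Gamma$ has odd order and acts freely on a homotopy sphere, its
Sylow subgroups are cyclic. Hence $\Gamma=A\rtimes B$, where
$A=\langle\alpha\rangle$ and $B=\langle\beta\rangle$ have coprime
orders, $\beta\alpha\beta^{-1}=\alpha^k$, and $k-1$ is prime to $|A|$.
Let $\delta$ be the order of $k$ modulo $|A|$. Then
$\Gamma_0=A\times\langle\beta^\delta\rangle$ is a cyclic normal
subgroup of index $\delta$. The group $\Gamma$ has a fixed point free
representation if and only if every prime divisor of $\delta$ divides
$|B|/\delta$. In that case it has one of complex dimension $\delta$,
and every prime divisor of $|\Gamma|$ divides $|\Gamma_0|$.

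Let $c$ generate $\Gamma_0$ and write $\beta c\beta^{-1}=c^j$. By
Corollary~\ref{powers} the eigenvalues of $R_c$, with their
multiplicities, are invariant under $z\mapsto z^j$ and
$z\mapsto z^{-1}$. These two maps generate a group of order $2\delta$
which acts freely on the primitive roots of unity of order
$|\Gamma_0|$. Therefore $\delta$ divides $m$.

We call a representation $\rho\colon\Gamma\to O(2m)$ a linear model of
$M$ if $\rho(a)$ is conjugate to $R_a$ for every $a\neq 1$. A linear
model acts freely on $S^n$.

\begin{prop}\label{model}
  If $M$ has a linear model $\rho$, then $M$ is simple homotopy
  equivalent to $M_0=S^n/\rho(\Gamma)$.
\end{prop}

\begin{proof}
  By obstruction theory there is an equivariant cellular map
  $f\colon\Sigma\to S^n$. Let $e$ be its degree, and let
  $H\subseteq\Gamma$ be cyclic of order $p>1$. We first show that
  $e\equiv\pm1\bmod p$, and that for $e=\pm1$ the induced map
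  $f_H\colon\Sigma/H\to S^n/H$ is a simple homotopy equivalence. The
  argument follows the theory of fake lens spaces in
  \cite[Section 14E]{Wa}.

  Both quotients map to $BH$ by $n$-connected maps. So $f_H$ is an
  isomorphism on homology in degrees below $n$, and $e$ is prime to
  $p$. Let $D$ be the algebraic mapping cone of $f$, considered as a
  based complex over $\Z H$. The homology of $D$ is a single group
  $\Z/e$, with trivial action, and so is the homology of
  $D\otimes_{\Z H}\Z$. Thus $D[1/e]$ is acyclic. Its torsion is a unit
  $x$ of $\Z[1/e]H$ with augmentation $\pm e^{\pm1}$. By
  Proposition~\ref{formula} the manifolds $\Sigma/H$ and $S^n/H$ have
  the same torsions, so $|\psi(x)|=1$ for all nontrivial characters
  $\psi$ of $H$.

  Let $\nu$ be the sum of the elements of $H$. The homology of $D$
  with coefficients in $\Z H/(\nu)$ is killed by $e$ and by $p$, so it
  vanishes. Hence the class of $x$ modulo $\nu$ is represented by an
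  integral element $y=\sum_{h}y_hh\in\Z H$. By adding multiples of
  $\nu$ we arrange that its augmentation $s=\sum y_h$ satisfies
  $|s|<p/2$. We have $s\equiv\pm e^{\pm1}\bmod p$, and in particular
  $s\neq 0$. Parseval's identity gives
  \[
  s^2+p-1=p\sum_h y_h^2\geq p|s|,
  \]
  that is, $(|s|-1)(|s|-p+1)\geq 0$. It follows that $s=\pm1$ and
  $y\in\pm H$. In particular $e\equiv\pm1\bmod p$. If $e=\pm1$, then
  $f_H$ is a homotopy equivalence and we can take $y=x$, so
  $x\in\pm H$. Since $\Wh(H)=(\Z H)^*/\pm H$ for finite cyclic $H$, the
  map $f_H$ is simple.

  We apply this to $\Gamma_0$ and to the Sylow subgroups of $\Gamma$.
  All prime divisors of $|\Gamma|$ are odd and divide $|\Gamma_0|$, so
  the signs agree and $e\equiv\pm1\bmod|\Gamma|$. By changing $f$ on
  the orbit of a small ball we can change $e$ by any multiple of
  $|\Gamma|$, so we may assume $e=\pm1$. Then $f$ induces a homotopy
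  equivalence $M\to M_0$ whose Whitehead torsion restricts to zero on
  every cyclic subgroup. By Artin induction this torsion has finite
  order. The torsion subgroup of $\Wh(\Gamma)$ is $SK_1(\Z\Gamma)$,
  which vanishes when all Sylow subgroups are cyclic; see
  \cite[Theorems 7.4 and 14.2]{Oli}. So the equivalence is simple.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{topology}]
  If $\Gamma$ is trivial, $M$ is a homotopy sphere, and if $|\Gamma|$
  is even we use Corollary~\ref{even}. In the remaining cases it
  suffices to find a linear model. If $\Gamma$ is cyclic with generator
  $a$, then $\rho(a)=R_a$ defines one by Corollary~\ref{powers}. If
  $n+1$ is a power of two, the odd divisor $\delta$ of $m$ equals one,
  and $\Gamma$ is cyclic.

  We are left with $n=5$ and $\delta=m=3$. Then $k$ has order three
  modulo each prime divisor $q$ of $|A|$. If $9$ did not divide $|B|$,
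  the subgroup of order three of $B$ would act nontrivially on the
  subgroup of order $q$ of $A$, contrary to Theorem~\ref{group}. So $9$
  divides $|B|$.

  The six eigenvalues of $R_c$ form a single orbit under $z\mapsto z^j$
  and $z\mapsto z^{-1}$. Let $\psi$ be the character of $\Gamma_0$
  which sends $c$ to one of them, and let $\rho$ be the induced
  representation of $\Gamma$ on $\C^3=\R^6$. Then $\rho(c)$ is
  conjugate to $R_c$, and by Corollary~\ref{powers} the same holds for
  all nontrivial elements of $\Gamma_0$.

  Now let $a\notin\Gamma_0$. Its image in $B$ has order divisible by
  $9$, so $a^3\neq 1$. The element $a^3$ lies in $\Gamma_0$ and
  commutes with $\Gamma_0$ and with $a$, so it is central. Hence
  $\rho(a^3)$ is a scalar $e^{i\theta}$. Since $\rho(a)$ permutes three
  complex lines cyclically, its eigenvalues on $\C^3$ are the three
  cube roots of $e^{i\theta}$. On the other hand $m_\theta(a^3)=3$, so
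  the three numbers $m_{\theta'}(a)$ with $3\theta'=\theta$ add up to
  $3$. We have to show that each of them is one.

  Otherwise some $Q'=Q_{\theta'}(a)$ has dimension at least two. Both
  $Q'$ and $\alpha Q'$ are closed symplectic submanifolds of
  $Q_\theta(a^3)$, which is a four dimensional manifold with the
  homology of $\CP^2$. If they are surfaces, they represent nonzero
  homology classes and so have nonzero intersection number. In either
  case they have a common point. The stabilizer of this geodesic is
  cyclic and contains $a$ and $\alpha a\alpha^{-1}$. So $a$ commutes
  with $\alpha a\alpha^{-1}a^{-1}$. This element is $\alpha^{1-k}$ or
  $\alpha^{1-k^2}$, and hence generates $A$. But $a$ does not
  centralize $A$. This contradiction shows that $\rho$ is a linear
  model.
\end{proof}

\section{Geometric Consequences}\label{conseq}

Theorem~\ref{lengths} counts iterated geodesics as well, but it also
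determines the least periods. Let $|\Gamma|$ be odd and let $p>1$. A
geodesic of $M$ has least period $2\pi/p$ exactly when the stabilizer
of a lift has order $p$. For $b$ of order $p$, the geodesics in
$Q_{2\pi/p}(b)$ with a larger stabilizer form a finite union of
submanifolds $Q_{2\pi/|b'|}(b')$. Since $Q_{2\pi/p}(b)$ is connected,
the dimensions decide whether these submanifolds cover it. Hence a
Besse metric on a spherical space form has the same least periods as
the round metric. In particular, if the order of the fundamental group
is odd, then all geodesics have the same length only in the simply
connected case, and the length of the shortest closed geodesic is
$2\pi$ divided by the largest order of an element of $\Gamma$.

The theorems also exclude Besse metrics on many manifolds covered by
spheres. Let $L$ be a lens space of dimension at least five whose
fundamental group has odd order $p\geq 5$. Then $\Wh(\Z_p)$ is
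infinite, and there are infinitely many manifolds $h$-cobordant to $L$
with different Reidemeister torsions; see \cite[Section 12]{Mi}. All of
them are homotopy equivalent to $L$ and covered by the standard sphere.
By Proposition~\ref{formula} only finitely many of them can carry a
Besse metric. By Theorem~\ref{group}, none of Petrie's manifolds with
nonabelian fundamental group of order $3p$ carries one.

Suppose that $n=2m-1$ and that $m$ has no prime factor larger than
three. If $|\Gamma|$ is odd, then $\delta$ is a power of three. If
$\delta>1$, Theorem~\ref{group} shows that $3$ divides $|B|/\delta$, so
in all cases $\Gamma$ has a fixed point free representation of complex
dimension $\delta$. As $\delta$ divides $m$, it acts freely and
orthogonally on $S^n$. Together with Corollary~\ref{even} this shows
that in these dimensions the fundamental groups of closed Besse
manifolds are exactly those of the spherical space forms.

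Some questions remain open. For noncyclic $\Gamma$ in a general
dimension we have not shown that the rotations $R_a$ fit together into
a linear model; for instance, we cannot exclude a nonabelian group of
order $55$ in dimension nine. Our methods do not determine the
$\rho$-invariant, which would be needed to replace simple homotopy
equivalence by homeomorphism in Theorem~\ref{topology}. Finally, we do
not know whether a lens space of odd order carries a Besse metric of
nonconstant curvature.

\begin{thebibliography}{MR23}

\bibitem[Bes78]{Be} A.~L. Besse, \emph{Manifolds all of whose geodesics
  are closed}, Ergeb. Math. Grenzgeb. 93, Springer, 1978.

\bibitem[Bre72]{Br} G.~E. Bredon, \emph{Introduction to compact
  transformation groups}, Academic Press, 1972.

\bibitem[Cha74]{Ch} T.~A. Chapman, Topological invariance of Whitehead
  torsion, \emph{Amer. J. Math.} 96 (1974), 488--497.

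\bibitem[Dit26]{Di} J.~Dittmer, The Berger conjecture for three
  dimensional manifolds, arXiv:2610.41006.

\bibitem[Fre92]{Fre} D.~S. Freed, Reidemeister torsion, spectral
  sequences, and Brieskorn spheres, \emph{J. Reine Angew. Math.} 429
  (1992), 75--89.

\bibitem[Fri87]{Fri} D.~Fried, Lefschetz formulas for flows,
  \emph{Contemp. Math.} 58, Part III (1987), 19--69.

\bibitem[GG81]{GG} D.~Gromoll and K.~Grove, On metrics on $S^2$ all of
  whose geodesics are closed, \emph{Invent. Math.} 65 (1981), 175--177.

\bibitem[GH09]{GH} M.~Goresky and N.~Hingston, Loop products and closed
  geodesics, \emph{Duke Math. J.} 150 (2009), 117--209.

\bibitem[Gor78]{Go} M.~Goresky, Triangulation of stratified objects,
  \emph{Proc. Amer. Math. Soc.} 72 (1978), 193--200.

\bibitem[Hin84]{Hi} N.~Hingston, Equivariant Morse theory and closed
  geodesics, \emph{J. Differential Geom.} 19 (1984), 85--116.

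\bibitem[Ill78]{Il} S.~Illman, Smooth equivariant triangulations of
  $G$-manifolds for $G$ a finite group, \emph{Math. Ann.} 233 (1978),
  199--220.

\bibitem[Lan20]{La} C.~Lange, On metrics on 2-orbifolds all of whose
  geodesics are closed, \emph{J. Reine Angew. Math.} 758 (2020), 67--94.

\bibitem[LS17]{LS} S.~Lin and B.~Schmidt, Real projective spaces with
  all geodesics closed, \emph{Geom. Funct. Anal.} 27 (2017), 631--636.

\bibitem[McC87]{Mc} J.~McCleary, On the mod $p$ Betti numbers of loop
  spaces, \emph{Invent. Math.} 87 (1987), 643--654.

\bibitem[Mil66]{Mi} J.~Milnor, Whitehead torsion, \emph{Bull. Amer.
  Math. Soc.} 72 (1966), 358--426.

\bibitem[MR20]{MR} M.~Mazzucchelli and M.~Radeschi, On the structure of
  Besse convex contact spheres, arXiv:2012.05389.

\bibitem[Oli88]{Oli} R.~Oliver, \emph{Whitehead groups of finite
  groups}, London Math. Soc. Lecture Note Ser. 132, Cambridge
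  University Press, 1988.

\bibitem[Ols09]{Ols} J.~Olsen, Three dimensional manifolds all of whose
  geodesics are closed, arXiv:0905.3760.

\bibitem[Pet71]{Pe} T.~Petrie, Free metacyclic group actions on homotopy
  spheres, \emph{Ann. of Math.} 94 (1971), 108--124.

\bibitem[Pri09]{Pr} C.~Pries, Geodesics closed on the projective plane,
  \emph{Geom. Funct. Anal.} 18 (2009), 1774--1785.

\bibitem[RW17]{RW} M.~Radeschi and B.~Wilking, On the Berger conjecture
  for manifolds all of whose geodesics are closed, \emph{Invent. Math.}
  210 (2017), 911--962.

\bibitem[Str08]{St} M.~Struwe, \emph{Variational methods}, 4th ed.,
  Springer, 2008.

\bibitem[Wal99]{Wa} C.~T.~C. Wall, \emph{Surgery on compact manifolds},
  2nd ed., Amer. Math. Soc., 1999.

\bibitem[Wil01]{Wi} B.~Wilking, Index parity of closed geodesics and
  rigidity of Hopf fibrations, \emph{Invent. Math.} 144 (2001),
  281--295.

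\bibitem[Wol11]{Wo} J.~A. Wolf, \emph{Spaces of constant curvature},
  6th ed., AMS Chelsea, 2011.

\bibitem[Yan80]{Ya} C.~T. Yang, Odd-dimensional wiedersehen manifolds
  are spheres, \emph{J. Differential Geom.} 15 (1980), 91--96.

\end{thebibliography}

\end{document}
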